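\documentclass[letterpaper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Pb}{\overline{\Pi}}
\newcommand{\uin}{u_{\mathrm{in}}}
\newcommand{\vout}{v_{\mathrm{out}}}

\title{Planar Reachability Under Failures\\ in Linear Space and Constant Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an optimal reachability oracle for planar digraphs subject to any constant number of failures. After deterministic $O(n)$-time preprocessing of a planar digraph $G$, an $O(n)$-space data structure decides whether $u$ reaches $v$ in $G-F$, for any set $F$ of $k$ vertices and edges, in $O(k^6)$ time. The number $k$ need not be known in advance.

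For a single failure, this improves all three bounds of the oracle of Italiano, Karczmarz and Parotsidis [SODA~'21], which needs $O(n\log^2 n/\log\log n)$ preprocessing time, $O(n\log n)$ space and $O(\log n)$ query time. It matches the bounds of Holm, Rotenberg and Thorup [FOCS~'15] for graphs without failures.

Our main tool is a linear-space data structure for plane acyclic digraphs. It reports in constant time how far a path between two query vertices can wind around two query faces.
\end{abstract}

\section{Introduction}

A reachability oracle stores a digraph so that one can quickly tell whether one vertex reaches another. For planar digraphs this problem is closed. Thorup~\cite{Tho04} achieved constant query time in $O(n\log n)$ space, and Holm, Rotenberg and Thorup~\cite{HRT15} reduced the space and the preprocessing time to $O(n)$. This is optimal, since even directed paths on $n$ labeled vertices take $\Omega(n\log n)$ bits to tell apart.

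In a \emph{$k$-sensitivity} oracle, a query also names a set $F$ of at most $k$ failed vertices or edges, and asks about $G-F$. With a fixed source and $k=1$, the dominator tree is such an oracle, and it has linear size and constant query time. In this paper we show that planar digraphs admit the same bounds for all sources at once, and for every constant $k$.

\paragraph{Related work.}
The closest earlier result is due to Italiano, Karczmarz and Parotsidis~\cite{IKP21}. Their 1-sensitivity oracle for planar digraphs uses $O(n\log n)$ space, is built in $O(n\log^2 n/\log\log n)$ time, and answers a query in $O(\log n)$ time. Chechik, Mozes and Weimann~\cite{CMW23} and Boneh et al.~\cite{BCGMW25} later obtained labeling schemes for one failure with polylogarithmic label size and query time. For $k$ failures one can use the distance oracle of Charalampopoulos, Mozes and Tebeka~\cite{CMT22}, which has query time $O(\sqrt{kn}\log^2 n)$ in $O(n\log n)$ space.

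In general digraphs, linear space and constant query time are known for single-source reachability under two failures~\cite{Cho16} and for strong connectivity under one failure~\cite{GIP20}. Strong connectivity under two failures, including the planar case, is studied in~\cite{GKT23}.

\paragraph{Our results.}
We work in the word RAM model and prove the following.

\begin{theorem}\label{t:main}
Given an $n$-vertex planar digraph $G$, one can deterministically construct in $O(n)$ time a data structure of size $O(n)$ with the following property. For any vertices $u,v$ and any set $F$ of $k\geq 1$ vertices and edges, it decides in $O(k^6)$ time whether $G-F$ contains a $u\to v$ path.
\end{theorem}

Thus preprocessing time, space and query time are all optimal for every constant $k$. We make no claim that the dependence on $k$ is optimal, and we do not treat the 2-reachability problem also studied in~\cite{IKP21}.

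\paragraph{Overview of our oracle.}
The oracle of~\cite{IKP21} pays a logarithmic factor for a recursion on separators. We use no separators. The $u\to v$ paths of a plane DAG correspond to integer potentials on its faces, and avoiding a failed vertex is a difference constraint on these potentials. So it suffices to know the largest possible potential difference between two given faces. We compute it in constant time, first in DAGs with a single sink and then across two adjacent layers of a general DAG. Strongly connected components are handled by the same data structure, because their duals are acyclic. A crossing argument joins the two cases: only $O(k)$ of the edges entering a component matter.

Several ingredients are classical. Face potentials and their lattice come from the theory of planar flows~\cite{KNK93,MN95}, where universal covers have also been used~\cite{Ericks10}. We use Kameda's two-number labels~\cite{Kam75} and Thorup's layers~\cite{Tho04}. The tree in Lemma~\ref{l:face} is an unbalanced relative of the decomposition of~\cite{HRT15}. Duality was applied to strong connectivity under deletions in~\cite{IKLS17}.

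\paragraph{Organization of the paper.}
Section~\ref{s:prelim} introduces potentials and extremal paths. Section~\ref{s:main} states our two technical results, Theorems~\ref{t:dag} and~\ref{t:scc}, and derives Theorem~\ref{t:main} from them. Section~\ref{s:sink} develops tools for single-sink DAGs. The two theorems are proved in Sections~\ref{s:dag} and~\ref{s:scc}.

\section{Preliminaries}\label{s:prelim}

Our graphs are connected (ignoring directions), may have parallel edges, and are embedded in the sphere. An embedding can be found in linear time~\cite{HT74}. A \emph{corner} is the angle between two consecutive edges at a vertex. We use a corner also as a name for its face. A \emph{wedge} is the set of edges between two corners of one vertex. Every statement below has a mirror image and a version with all edges reversed, and we preprocess for these as well.

The following queries take $O(1)$ time after deterministic linear-time preprocessing, and we use them freely:
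\begin{itemize}
\item reachability in a planar digraph~\cite{HRT15};
\item lowest common ancestors (LCA)~\cite{HT84} and level ancestors~\cite{BV94}, and hence the child of a node that leads to a given descendant;
\item the next entry above, or below, a given value in an integer sequence whose consecutive entries differ by $O(1)$~\cite{BV94};
\item the maximum on a tree path, if the weights are given in sorted order~\cite{DLW14}. Our weights can always be radix sorted.
\end{itemize}

\paragraph{Potentials.}
We view a walk as an integer combination of edges, where an edge traversed backwards counts $-1$. Every circulation $Z$ has a \emph{potential} $\varphi$ on the faces, unique up to an additive constant, such that $\varphi(\text{left of }e)-\varphi(\text{right of }e)=Z(e)$ for every edge $e$. For faces $a,b$ we write $\langle Z;a,b\rangle=\varphi(b)-\varphi(a)$.

\paragraph{Extremal paths.}
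Suppose $u$ reaches $v\neq u$ in a plane DAG, and let $K(u,v)$ be the union of all $u\to v$ paths.

\begin{fact}\label{f:st}
In $K(u,v)$ the in-edges of every vertex are consecutive. Every face has exactly one corner between two out-edges, its \emph{bottom}, and exactly one between two in-edges, its \emph{top}. It is therefore bounded by two directed paths, its \emph{left} and \emph{right side}.
\end{fact}
\begin{proof}
Each vertex other than $u,v$ has at least two corners between an in-edge and an out-edge. Each face has at least one bottom and one top. By Euler's formula, these account for all corners.
\end{proof}

For a face $a$ of the DAG, take the left side of the face of $K(u,v)$ that contains $a$. Extend it to a $u\to v$ path in $K(u,v)$, using rightmost out-edges going forward and rightmost in-edges going backward. Call this path $\Pi_a(u,v)$, and let $\Pb_a(u,v)$ be given by the mirror-image definition. Note that once a rightmost extension has a face on its right, it follows the left side of that face to its end.

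\begin{lemma}\label{l:extremal}
$\Pi_a(u,v)$ is the unique $u\to v$ path $\Pi$ such that $\langle \Pi'-\Pi;a,b\rangle\leq 0$ for all $u\to v$ paths $\Pi'$ and all faces $b$. Symmetrically, $\Pb_b(u,v)$ satisfies this inequality for all $a$. In particular, every $u'\to v'$ subpath of $\Pi_a(u,v)$ equals $\Pi_a(u',v')$.
\end{lemma}
\begin{proof}
Let $\Pi=\Pi_a(u,v)$ and work in $K(u,v)$. The potential of $\Pi'-\Pi$ does not increase when we cross an edge outside $\Pi$ from left to right, or an edge of $\Pi$ from right to left. We show that such moves lead from $a$ to every face.

Only in-edges touch the forward extension from the right, and only out-edges touch the backward extension from the right. So we reach all faces along the right of $\Pi$, and then all those along its left. If some faces were not reached, every edge on their boundary would have them on its left. This boundary would contain a directed cycle, which is impossible.

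Two paths with the stated property differ by a circulation of constant potential, so they are equal. The claim on subpaths follows by exchanging the subpath.
\end{proof}

\section{Reachability Under Failures}\label{s:main}

Our first technical result concerns acyclic graphs.

\begin{theorem}\label{t:dag}
A plane DAG can be preprocessed in linear time as follows. The preprocessing implicitly fixes, for each vertex $v$, a non-oriented walk $\rho(v)$ from a common root to $v$. For a $u\to v$ walk $\Pi$ put $w_{a,b}(\Pi)=\langle\rho(u)+\Pi-\rho(v);a,b\rangle$. Given faces $a,b$ and vertices $u\neq v$ such that $u$ reaches $v$, one can compute in $O(1)$ time:
\begin{enumerate}
\item the maximum $W(u,v;a,b)$ of $w_{a,b}(\Pi)$ over all directed $u\to v$ paths $\Pi$;
\item a list of $O(1)$ edges that includes the first and last edges of $\Pi_a(u,v)$ and of $\Pb_a(u,v)$.
\end{enumerate}
\end{theorem}

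The weight $w_{a,b}$ is additive under concatenation. By subdividing all edges beforehand, we can also obtain the weight of any single edge.

Now let $G$ be the input graph. We subdivide every edge, so that only vertices fail. We attach to each vertex $z$ a new source $z_{\mathrm{in}}$ and a new sink $z_{\mathrm{out}}$, and ask whether $\uin$ reaches $\vout$. In each strongly connected component $S$ we fix a spanning tree $T_S$ directed towards its root. Contracting these trees and deleting loops gives a plane DAG $D$. We regard the components as vertices of $D$, and the edges of $D$ as edges of $G$.

\begin{theorem}\label{t:scc}
After linear preprocessing of $G$, the following query takes $O(k^4)$ time. We are given a component $S$, a set $F$ of at most $k$ of its vertices, a vertex $y$ of $S-F$, and an edge $g$ leaving $S$. The output consists of $O(k)$ wedges at $S$ in $D$. An edge that leaves $S$ and lies in the same face of $S$ as $g$ belongs to one of them iff its tail is reachable from $y$ in $S-F$.
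\end{theorem}

We first use Theorem~\ref{t:dag} to handle failures in $D$.

\begin{lemma}\label{l:block}
Suppose we are given distinct vertices $x,y$ of $D$, a wedge at each of them, and at most $k$ other vertices. Call an $x\to y$ path \emph{admissible} if it starts and ends in the given wedges and avoids the other given vertices. In $O(k^3)$ time one can find the first and the last edge of the wedge at $y$ that ends an admissible path, or report that there is no such path.
\end{lemma}
\begin{proof}
Assume that $x$ reaches $y$. Let $K=K(x,y)$ and $W(a,b)=W(x,y;a,b)$. For a corner $c$ at $y$, the last edges of $\Pi_c(x,y)$ and $\Pb_c(x,y)$ are the edges of $K$ nearest to $c$ on its two sides. We find them by testing the listed edges for reachability. The same applies at $x$. So we can test whether a wedge at $x$ or $y$ contains an edge of $K$.

For a vertex $z$ of $K$ that must be avoided, we find an out-edge of $z$ in $K(z,y)$, and then the two in-edges of $z$ in $K(x,z)$ nearest to it. By Fact~\ref{f:st}, they span a wedge whose edges in $K$ are exactly the in-edges of $z$ in $K$. Hence a path is admissible iff it avoids $O(k)$ known wedges. Each of these is used by some $x\to y$ path, and by no path twice.

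A nonnegative integral unit flow in a DAG is a path. Therefore the potentials of the circulations $\rho(x)+\Pi-\rho(y)$ are exactly the integer solutions of a system of difference constraints, one per edge. The function $W$ is the shortest-path metric of this system. The flow through a wedge with suitably ordered end corners $c,c'$ is $\varphi(c')-\varphi(c)$ plus a constant. So avoiding the wedge is the constraint $\varphi(c')-\varphi(c)\leq W(c,c')-1$.

Let $C$ consist of the end corners of the wedges to be avoided and of the given wedge at $y$. Run the Floyd--Warshall algorithm on $C$, using the bounds $W$ and the new constraints. An admissible path exists iff there is no negative cycle. In that case let $d$ denote the resulting distances. Given $d$, the feasibility of one further constraint can be tested in $O(k^2)$ time. In particular, in this time we can test whether a given edge ends an admissible path.

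Let $c$ be an end corner of the given wedge at $y$, and normalize $\varphi(c)=0$. The two edges we seek end the admissible paths with pointwise largest and pointwise smallest potential. The largest potential is
\[
\varphi^*(b)=\min_{c'\in C}\bigl(d(c,c')+W(c',b)\bigr).
\]
By Lemma~\ref{l:extremal}, $W(c',\cdot)$ is a potential of $\Pi_{c'}(x,y)$. If an edge carries flow under $\varphi^*$, and $c'$ attains the minimum at the face on its right, then this edge lies on $\Pi_{c'}(x,y)$. The smallest potential is symmetric. It thus suffices to test the $O(k)$ edges listed for the corners in $C$.
\end{proof}

Fix a query $(u,v,F)$. A component is \emph{damaged} if it meets $F$. An edge of $D$ is \emph{reached} if its tail in $G$ is reachable from $\uin$ in $G-F$. It is \emph{useful} if its head reaches $\vout$ in $D$.

Let $S$ be a damaged component with a useful out-edge $g$. For each failed vertex $x$ of $S$, the edges of $D$ incident to the subtree of $x$ in $T_S$ form a wedge at $S$. Cut the cyclic order at $S$ at the ends of all these wedges and on both sides of $g$. In each of the resulting $O(|F\cap S|)$ wedges take the first and the last reached in-edge. We call these edges the \emph{entries} of $S$.

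\begin{lemma}\label{l:entry}
A useful out-edge $g'$ of $S$ is reached iff its tail is reachable in $S-F$ from the head of an entry.
\end{lemma}
\begin{proof}
The ``if'' direction is clear. Conversely, let $P$ be a path in $S-F$ from the head of a reached in-edge $e$ to the tail of $g'$. Suppose $e$ is not an entry. Then it lies between the two entries $e_1,e_2$ of its wedge. Form a non-oriented simple cycle $\Gamma$ in $G$ from $e_1$, $e_2$, the path of $T_S$ between their heads, and a path between their tails. The last path can be chosen within components that strictly precede $S$ in $D$, because both tails are reachable from $\uin$.

The edges $e$ and $g$ lie on opposite sides of $\Gamma$. The edges $g$ and $g'$ lie on the same side, since both lead to $\vout$ through components that strictly follow $S$. So $P$ contains a vertex $z$ of $\Gamma$. In $T_S$, this vertex is an ancestor of the head of some $e_j$, and it lies at or below the LCA of the two heads. A failed vertex on the tree path from that head to $z$ would be an ancestor of only one of the heads. Then $e_1$ and $e_2$ would lie in different wedges. Hence the head of $e_j$ reaches $z$, and so the tail of $g'$, in $S-F$.
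\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
We process the damaged components that reach $\vout$ in topological order. We maintain a set of \emph{source wedges}, which initially holds the out-edge of $\uin$. The invariant is that a useful out-edge of a processed component is reached iff it lies in a source wedge at that component.

Let $S$ be the next component. By the invariant, an in-edge of $S$ is reached iff it ends a path of $D$ that starts in a source wedge and has no damaged inner vertex. We obtain a useful out-edge $g$ from Theorem~\ref{t:dag}, and the entries of $S$ from Lemma~\ref{l:block}. All useful out-edges of $S$ lie in the face of $S$ that contains $\vout$. We apply Theorem~\ref{t:scc} to each head of an entry that has not failed, and add the resulting wedges. By Lemma~\ref{l:entry} the invariant is preserved. At the end we test in the same way whether the in-edge of $\vout$ is reached.

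In total we examine $O(k)$ wedges for entries and create $O(k^2)$ source wedges. So we make $O(k^3)$ calls to Lemma~\ref{l:block} and $O(k)$ calls to Theorem~\ref{t:scc}. The query takes $O(k^6)$ time.
\end{proof}

\section{Single-Sink Planar DAGs}\label{s:sink}

In this section $U$ is a plane DAG with $N$ edges and a single sink $r$. The in-edges of $r$ are called \emph{ports}. We write $K(u)=K(u,r)$ for the subgraph reachable from $u$. All lemmas of this section assume linear-time preprocessing.

A \emph{fork} $(g,g')$ is the angle that extends clockwise from an out-edge $g$ of a vertex to its next out-edge $g'$, where possibly $g'=g$. For an in-edge $e$ lying in this fork we put $L(e)=g'$ and $R(e)=g$. These parent pointers define two forests $L$ and $R$ on the edges, rooted at the ports. The \emph{$L$-path} of $e$ is $e,L(e),L(L(e)),\dots$, and the \emph{$R$-path} is defined likewise. Inside $K(u)$ these paths make leftmost and rightmost choices, respectively. The bottom of a face of $K(u)$ is a fork $(g,g')$. The left side of the face follows the $R$-path of $g$, and its right side follows the $L$-path of $g'$.

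To draw $L$ as a plane tree rooted at $r$, split every other vertex into one \emph{copy} per fork $(g,g')$. This copy receives $g'$ and all edges inside the fork. The forest $R$ is drawn symmetrically.

\subsection{Finding a face of $K(u)$}

\begin{lemma}\label{l:face}
Given a vertex $u\neq r$ and a face $a$ of $U$, one can find in $O(1)$ time the bottom fork of the face of $K(u)$ that contains $a$.
\end{lemma}
\begin{proof}
Put a new source in every face and join it to all corners of that face. This changes no $K(u)$, and all faces become triangles. Replace $a$ by one of its triangles.

We build a tree of open regions. The root is the whole sphere, and its \emph{seed} is any new source. The children of a region $A$ with seed $\sigma_A$ are the faces of $K(\sigma_A)$ inside $A$. Let $B$ be a child, with bottom fork at the vertex $w_B$. If $w_B=\sigma_A$, then $B$ is a triangle and becomes a leaf. Otherwise the fork contains an edge from a new source, which we take as $\sigma_B$. This seed reaches $w_B$, and hence the whole boundary of $B$.

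We say that $A$ \emph{owns} the vertices of $K(\sigma_A)$ inside $A$. No edge enters a region from its boundary. So the tree is built by searches that visit each edge once. Each original vertex $z\neq r$ has a unique owner $A$. By Fact~\ref{f:st}, exactly one fork at $z$ contains in-edges of $K(\sigma_A)$. We call it the \emph{entry fork} of $z$. The other forks at $z$ are bottoms of children of $A$.

Say that $u$ \emph{hits} a non-root region $B$ if $u$ lies inside $B$ and reaches $w_B$. If $u$ lies inside $B$, then outside $B$ the graph $K(u)$ is contained in $K(w_B)$, with equality if $u$ hits $B$. Let $p(u)$ be the smallest region hit by $u$, or the root if there is none, and put $p(B)=p(w_B)$. These pointers form a second tree, in which the proper ancestors of $u$ are the root and the regions hit by $u$. We compute them in reverse topological order. Namely, $p(u)$ is the smallest of the following regions, over all out-neighbors $v$ of $u$: the region $p(v)$, and the child of the owner of $v$ that contains $u$, if its bottom is at $v$.

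To answer a query, let $A$ be the smallest region containing $u$ and $a$, and let $A'$ be its child containing $a$. If $u$ reaches $w_{A'}$, then $A'$ is a face of $K(u)$ and we are done. Otherwise a $\sigma_A\to w_{A'}$ path avoids $K(u)$, so $a$ and $\sigma_A$ lie in the same face of $K(u)$.

Let $B$ be the largest proper descendant of $A$ hit by $u$, and put $z=w_B$. If there is no such region, put $z=u$. We claim that the answer is the entry fork of $z$. Consider a region $B'\neq A$ on the tree path from the owner of $z$ to $A$. It is not hit by $u$. Its seed and the seed of its parent both reach $w_{B'}$, by paths that avoid $K(u)$. So $\sigma_A$ lies in the same face of $K(u)$ as the seed of the owner of $z$. A path from this seed to $z$ avoids $B$, so it meets $K(u)$ only at $z$. It arrives through the entry fork, which proves the claim.

It remains to find $B$. If $A$ owns $u$, then $B$ does not exist. Otherwise let $A''$ be the child of $A$ containing $u$. If $u$ hits $A''$, then $B=A''$. If not, note that $w_{A''}$ hits every region above $A''$ that $u$ hits. So in the second tree, the LCA of $u$ and $A''$ is the first ancestor of $u$ that contains $A$. Its child towards $u$ is $B$, or is $u$ itself if $B$ does not exist.
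\end{proof}

\subsection{Coordinates and extremal paths}

Fix a corner at $r$ and order the ports from left to right, starting there. Let $\alpha(e)\in\{1,\dots,N\}$ be the postorder number of $e$ in $L$, when roots and children are visited from left to right. Let $\beta(e)$ be its postorder number in $R$, when they are visited from right to left.

Fix $u$, remove the points $u$ and $r$ from the sphere, and lift $K(u)$ to the universal cover. The part between any two lifts of a $u\to r$ path is a planar $st$-graph, with source and sink on the outer face. We use the following standard properties of such graphs~\cite{DETT99,Kam75,KNK93}.
\begin{itemize}
\item Source-to-sink paths form a lattice when ordered from left to right. The meet and the join of two paths use only edges of these paths.
\item Of two distinct edges, either one precedes the other on a path, or one is \emph{left of} the other. Here $e$ is left of $e'$ iff $e'$ is strictly right of the rightmost path through $e$. Equivalently, $e$ is strictly left of the leftmost path through $e'$.
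\item If $e$ precedes $e'$, it comes earlier in both postorders. If $e$ is left of $e'$, it comes earlier in the postorder of $L$ and later in that of $R$.
\end{itemize}
The lifts of the fixed corner divide the lifted ports into \emph{turns}, numbered by the integers from left to right. Suppose the $L$-path and the $R$-path of a lift of $e$ end in turns $j$ and $j+\tau$. Then the two postorders of the cover are given by
\[
\tilde\alpha=\alpha(e)+jN,\qquad \tilde\beta=\beta(e)-(j+\tau)N.
\]
From one edge of a lifted path to the next, each coordinate grows by less than $N$. Otherwise the first edge would also precede a neighboring lift of the second, and $U$ would have a cycle. It follows that $\tau=\tau(e)$ is $0$ for ports, and that otherwise
\[
\tau(e)=\begin{cases}\tau(L(e))+1&\text{if }\beta(L(e))<\beta(e),\\ \tau(L(e))&\text{if }\beta(L(e))>\beta(e).\end{cases}
\]
So $\tau$ does not depend on $u$, and we compute it in linear time.

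\begin{lemma}\label{l:single}
Suppose $u$ reaches $v\neq r$, where possibly $u=v$. Let $e_u,e_v$ be out-edges of $u,v$ with $L$-paths $\ell_u,\ell_v$, and let $a,b$ be faces. In $O(1)$ time one can compute:
\begin{enumerate}
\item the maximum of $\langle\Pi+\ell_v-\ell_u;a,b\rangle$ over all $u\to v$ paths $\Pi$;
\item the first edge of $\Pi_a(u,r)$;
\item if $u\neq v$, a list of $O(1)$ edges that includes the first and last edges of $\Pi_a(u,v)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{l:face} we may take $a,b$ to be faces of $K(u)$ with known bottom forks. Number their lifts $a_i,b_i$ from left to right. For a lifted $u\to r$ path $P$, let $m(P,a)$ be the least $i$ such that $a_i$ is right of $P$. Then $m(P,\cdot)-m(P',\cdot)$ is a potential of $P-P'$.

Fix a lift of $\ell_v$. The lifted paths that end with it correspond to the $u\to v$ paths, and they form an interval $[P_{\min},P_{\max}]$ of the lattice. Here $P_{\min}$ is the leftmost path through $e_v$. The path $P_{\max}$ follows the rightmost path through $e_v$ up to $v$, and then follows $\ell_v$.

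Put $i=m(P_{\min},a)$, and let $(g,g')$ be the bottom of $a_i$. Let $P_a$ be the rightmost path through $g$. It is the rightmost path that has $a_i$ on its right. The meet $P^*$ of $P_{\max}$ and $P_a$ lies in our interval, and $m(P^*,a)=i$. Any path $P$ in the interval has $m(P,a)=i+d$ for some $d\geq 0$. It lies weakly left of $P_{\max}$, and of $P_a$ shifted by $d$ turns. Hence
\[
m(P,b)-m(P,a)\leq\min\{m(P_{\max},b),\,m(P_a,b)\}-i=m(P^*,b)-m(P^*,a).
\]
By Lemma~\ref{l:extremal}, $P^*$ is a lift of $\Pi_a(u,v)\ell_v$. The required maximum is the above value minus $m(\ell_u,b)-m(\ell_u,a)$, for any lift of $\ell_u$.

To evaluate $m$, consider a lifted face with bottom $(h,h')$. The lift of $h'$ is the first one after $h$ in the order $\tilde\alpha$. The face is:
\begin{itemize}
\item right of the rightmost path through an edge $e$ iff $e$ is left of $h'$;
\item left of the leftmost path through $e$ iff $h$ is left of $e$ (this covers $P_{\min}$ and $\ell_u$);
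\item right of $P_{\max}$ iff $e_v$ is left of $h'$ or $e_v$ precedes $h$.
\end{itemize}
Each condition consists of $O(1)$ linear inequalities in the index of the lift. This proves item 1.

The first edge of $P^*$ is that of $P_{\max}$ or of $P_a$, and $P_a$ is a lift of $\Pi_a(u,r)$. The rightmost path through $e$ starts with the last lifted out-edge of $u$ whose $\tilde\alpha$ is at most that of $e$. So we need the cyclic predecessor of $\alpha(e)$ in the set $A_u=\{\alpha(h):h\text{ leaves }u\}$. In the drawing of $L$, the copies of each vertex can be joined by a star that touches each copy just right of its out-edge. These stars are disjoint, so the sets $A_u$ form a noncrossing partition. Their spans and their gaps thus form a laminar family. The gap of $A_u$ containing $\alpha(e)$ is found by a level ancestor query in the tree of this family.

Finally, let $h$ be the rightmost out-edge of $v$ in $K(u)$. The face of $K(v)$ containing $u$ has a bottom of the form $(h,h')$, so Lemma~\ref{l:face} finds $h$. The path $P^*$ enters $v$ either by the $R$-path of $g$, or by the rightmost in-edge of $v$ in $K(u)$. The latter lies on the left side of the face of $K(u)$ to the right of $h$. By Lemma~\ref{l:face}, this side also follows the $R$-path of a known edge. In both cases the in-edge is the child of $h$ in $R$ towards a known descendant.
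\end{proof}

\subsection{The ports reachable from a vertex}

A \emph{nested system} assigns to each position $p$ of a list an interval $J(p)\ni p$, such that $p\in J(q)$ implies $J(p)\subseteq J(q)$. For a position $\pi$ we write $\St(\pi)=\{p:\pi\in J(p)\}$.

\begin{lemma}\label{l:ports}
There are two nested systems on the ports of $U$ with the following property. For each $v\neq r$, the set $X_v$ of ports reachable from $v$ is the union of two sets of the form $I\cap\St(\pi)$, one from each system, where $I$ is an interval. The systems and all these pairs $(I,\pi)$ can be computed in linear time.
\end{lemma}
\begin{proof}
Let $\theta(v)$ be the least value of $\alpha$ on the out-edges of $v$. For a port $p$, let $\kappa(p)$ be the least value of $\theta$ on the vertices that reach $p$. Fix $v$, and let $g$ be its out-edge with $\alpha(g)=\theta(v)$. Let $I$ be the interval from the port of the $L$-path of $g$ to $\max X_v$. We work in the cover for $K(v)$. Let $P_0$ be the lift of this $L$-path that ends in turn $0$.

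We claim that if $p_1<p<p_2$, where $p_1,p_2\in X_v\cap I$ and $\kappa(p)\leq\theta(v)$, then
\begin{equation}\label{e:key}
p\in X_v\qquad\text{and}\qquad \kappa(p)\geq\min\{\kappa(p_1),\kappa(p_2)\}.
\end{equation}
Using joins, choose lifted paths $P_0\leq P_1\leq P_2$ such that $P_j$ ends with $p_j$ in turn $0$. Let $h$ be an edge with $\alpha(h)=\kappa(p)$ whose tail $z$ reaches $p$. Suppose a path from $z$ to $p$ avoids the projections of $P_1$ and $P_2$, except at $r$. Then $z$ has a lift strictly between $P_1$ and $P_2$. An $L$-path turns to the next out-edge clockwise at every vertex, including $v$. So it crosses no other $L$-path, and it crosses no directed path from left to right. The $L$-path of $h$ therefore stays between $P_0$ and $P_2$. It merges into $P_0$ from the right or ends at a later port of turn $0$. This gives $\alpha(h)>\alpha(g)$, a contradiction. Hence the path from $z$ to $p$ meets $P_1$ or $P_2$. Then $v$ reaches $p$, and $z$ reaches $p_1$ or $p_2$, which proves~\eqref{e:key}.

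Let $J(p)$ be the maximal interval around $p$ on which $\kappa\geq\kappa(p)$. This is a nested system. Let $\pi$ maximize $\kappa$ on $X_v\cap I$. By~\eqref{e:key}, we have $X_v\cap I=\{p\in I:\kappa(p)\leq\theta(v)\}$. Also, on this set $\kappa$ is nondecreasing up to $\pi$ and nonincreasing afterwards. Therefore $X_v\cap I=I\cap\St(\pi)$.

The ports in $X_v\cap I$ are exactly those reached from $v$ by a path along which $\alpha$ increases, that is, along which the turn of the $L$-path stays the same. So $\kappa$, $I$ and $\pi$ are computed for all vertices by dynamic programming over a topological order. For $\pi$ we use suffix maxima over the out-edges of each vertex, sorted by $\alpha$.

The mirror image gives the second system and an interval $I'$. Suppose all out-edges $h$ of $v$ have $\tau(h)\leq1$. Then every lifted port reachable from $h$ lies in the turn of its $L$-path or in that of its $R$-path, so $X_v\subseteq I\cup I'$. If instead some $h$ has $\tau(h)\geq2$, then it reaches all lifted ports of $K(v)$ in a whole turn. Its head then has the same set of ports as $v$, and we reuse the pairs of the head.
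\end{proof}

\begin{lemma}\label{l:two}
Consider two nested systems on the same list. Given positions $\pi_1,\pi_2,x,y$, one can find the first and the last element of $\St_1(\pi_1)\cap\St_2(\pi_2)\cap[x,y]$ in $O(1)$ time.
\end{lemma}
\begin{proof}
In a nested system, let the parent of $p$ be the first $q>p$ with $p\in J(q)$. The descendants of $q$ are then the positions of $J(q)$ up to $q$. So for $x\geq\pi$, the elements of $\St(\pi)$ from $x$ onwards are the common ancestors of $\pi$ and $x$. Any path to a root can be restricted to an interval by LCA and level ancestor queries. There is a symmetric forest directed to the left.

Assume $\pi_1\leq\pi_2$, and split $[x,y]$ at $\pi_1$ and $\pi_2$. Suppose first that $x\geq\pi_2$, and let $p_j$ be the first element of $\St_j(\pi_j)$ from $x$ onwards. The intervals $J_1(p)\cap J_2(p)$ form a third nested system. From $x$ onwards, the elements of $\St_1(\pi_1)\cap\St_2(\pi_2)$ are the common ancestors of $p_1$ and $p_2$ in its forest. The case $y\leq\pi_1$ is symmetric.

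Now suppose $[x,y]\subseteq[\pi_1,\pi_2]$. The set $\St_1(\pi_1)\cap[x,y]$ is a tree path. Let $p$ be its first element in $\St_2(\pi_2)$, if there is one. For earlier elements, $J_2$ ends before $\pi_2$. Later elements lie in $J_2(p)$, so their intervals are contained in $J_2(p)$. Thus $p$ is the first element of the path that maximizes the right end of $J_2$, and a path maximum query finds it. The last element is found symmetrically, with the two systems exchanged.
\end{proof}

\section{Proof of Theorem~\ref{t:dag}}\label{s:dag}

\subsection{Layers}

Let $D$ be the given DAG. Attach a new sink $s$ to an arbitrary vertex and let $V_0=\{s\}$. Following~\cite{Tho04}, let $V_i$ consist of the remaining vertices that reach an earlier layer if $i$ is odd, and of those reachable from an earlier layer if $i$ is even. Every edge between different layers goes from an odd layer to an adjacent even layer. So a directed path changes its layer at most once.

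Let $U_i$ be obtained by deleting the layers after $V_i$, contracting the layers before $V_i$ to one vertex, deleting loops, and reversing all edges if $i$ is even. This is a single-sink DAG. Its ports are the edges between $V_i$ and $V_{i-1}$. The total size of these graphs is linear.

Split the vertices of each $V_i$ into copies according to the forest $L$ of $U_i$. Attach each port of $U_{i+1}$ to the copy whose fork contains it. This turns $D$ into a plane tree $T$ rooted at $s$. We embed $U_i$ by contracting the part $T_{<i}$ of $T$ that lies in earlier layers. For a copy $x$, let $\rho(x)$ be the path of $T$ from $s$ to $x$. For a vertex $v$, define $\rho(v)$ using an arbitrary fixed copy.

We also need to translate faces of $D$ into faces of $U_i$.

\begin{lemma}\label{l:locate}
Suppose the vertices of a plane graph have integer levels that differ by at most $2$ along each edge. The level of an edge is the larger level of its ends. Let $T$ be a rooted spanning tree along which levels do not decrease away from the root. Let $G_i$ consist of the edges of level $i$, assumed to exist, and the edges of $T$ of smaller level. After linear preprocessing, the face of $G_i$ containing a given corner can be found in $O(1)$ time.
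\end{lemma}
\begin{proof}
Walk around $T$. Each step follows a tree edge or crosses the end of a non-tree edge. We stay in one face of $G_i$ until the first step at an edge of level $i$. With each step we store the face, in the graph of its own level, in which it begins. The levels of consecutive steps differ by at most $2$. So the next step with level in $[i-2,i+2]$ is found in $O(1)$ time. Every such step stores a pointer to the next step of level $i$.
\end{proof}

We apply the lemma to $T$, with the copies of each vertex joined by a path of non-tree edges. Then $U_i$ is a contraction of $G_i$ with the same faces. Hence Lemma~\ref{l:single} answers every query with $u,v$ in the same layer, for any choice of their copies. In an even layer we exchange $u$ with $v$ and $a$ with $b$, and use the mirror image where needed.

\subsection{Paths that change their layer}

Assume that $u\in V_i$ and $v\in V_{i+1}$ with $i$ odd. The case $v\in V_{i-1}$ is handled in the same way after reversing all edges, which changes neither $T$ nor the graphs $U_j$.

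In this subsection, ports are those of $U_{i+1}$, directed as in $D$. A port is \emph{live} if it lies in $K=K(u,v)$. Every $u\to v$ path uses exactly one live port $e$. Since $e$ is an edge of $T$, the weight of the path is the sum of the weights of its two parts, measured at the copies that $e$ joins. By Lemma~\ref{l:extremal}, the two parts of an extremal path are extremal. Theorem~\ref{t:dag} therefore follows from the next lemma and its mirror image, by applying Lemma~\ref{l:single} on both sides of each listed port.

\begin{lemma}\label{l:interface}
After linear preprocessing, one can list in $O(1)$ time $O(1)$ live ports, one of which lies on $\Pi=\Pi_a(u,v)$.
\end{lemma}
\begin{proof}
Contract $T_{<i}$ to the sink $r$ of $U_i$. Let $X$ be the graph $K(u)$ of $U_i$. Let $Y$ be the graph $K(v)$ of $U_{i+1}$, directed as in $D$. Let $\Phi$ be the face of $X$ containing $v$, with bottom $(g,g')$ and left side $Q$. All live ports enter $\Phi$ from its boundary.

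\emph{Searching among live ports.}
Draw the forest $R$ of $U_i$ as a tree. A port in the fork $(h,h')$ is attached to the copy of this fork, and we say that it \emph{belongs to} $h$. Walk around the tree from right to left and list the ports, adding one dummy position inside the subtree of each edge. Give a port that belongs to $h$ the interval spanned by the subtree of $h$, and give each dummy a singleton interval. This is a nested system. The ports whose interval contains the dummy of $g$ are those that belong to the $R$-path of $g$.

Contracting this tree embeds $U_{i+1}$ with its ports in the listed order. We apply Lemma~\ref{l:ports} to this embedding, again adding the dummies as singletons. By Lemma~\ref{l:two}, we can find predecessors and successors in the set $E_R$ of live ports that belong to the $R$-path of $g$. Define $E_L$ symmetrically, using the $L$-path of $g'$. Every live port is in $E_R\cup E_L$. Both lists order live ports as the boundary of $\Phi$ does, starting from its top. Both also induce the same cyclic order on the ports of $Y$, up to direction, because these ports are joined by a connected subgraph of $V_{i+1}$.

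For a vertex $z$ entered by an edge of $Q$, let $\mathrm{next}(z)$ be the first live port on the right of $Q$ at $z$ or later. It is the predecessor in $E_R$ of the subtree of that edge.

\emph{The list.}
Let $g_a$ be the first edge of the left side of the face of $X$ containing $a$. Let $h$ be the last edge of the left side of the face of $Y$ containing $a$. Both are given by Lemmas~\ref{l:locate} and~\ref{l:face}. Following rightmost in-edges of $Y$ backward from $h$ leads to a port $p$, which is the root of $h$ in one of the two forests of $U_{i+1}$. We list those of the following ports that exist and are live:
\begin{enumerate}
\item[(a)] the first and last elements of $E_R$ and of $E_L$;
\item[(b)] $\mathrm{next}(z)$, where $z$ is the tail of the first element of $E_R$;
\item[(c)] $\mathrm{next}(z)$, where $z$ is the vertex at which the $R$-paths of $g_a$ and $g$ merge;
\item[(d)] $p$ and its cyclic neighbors in $E_R$ and in $E_L$.
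\end{enumerate}

\emph{Correctness.}
Every edge of $X$ outside $K$ leads to $r$ by a path that avoids $K$. So all such edges lie in the face $B_0$ of $K$ that contains $r$. Every other face of $K$ is a face of $X$ or lies inside $\Phi$. Let $A$ be the face of $K$ containing $a$. There are three cases.

\textbf{1.} Suppose $A=B_0$, so that $\Pi$ follows the left side of $B_0$ to its top. Let $z$ be the top vertex of $\Phi$. If $z\notin K$, then $B_0$ contains the part of $\Phi$ next to $z$. Its two sides then contain the live ports cyclically nearest to the top of $\Phi$, and these are listed in~(a). If $z\in K$, then the top corner of $\Phi$ contains live ports, and they are the only out-edges of $z$ in $K$. The top of $B_0$ is then also at $z$. So $\Pi$ leaves $z$ by the rightmost of these ports, which is listed in~(b).

\textbf{2.} Suppose $A$ is a face of $X$. Then $\Pi$ contains $g_a$ and follows the $R$-path of $g_a$ until it deviates from it. If it deviates to the left, the next edge of the $R$-path is not in $K$ and lies in $B_0$. Then $\Pi$ follows the left side of $B_0$ to its top, and we conclude as in case 1. If it deviates to the right, it takes a port in a corner of $\Phi$ on the right of an edge of $Q$. So the $R$-path of $g_a$ has merged with that of $g$ at this vertex or earlier. From the merge vertex onwards, $\Pi$ takes the first live port on its right. This port is listed in~(c).

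\textbf{3.} Suppose $A\subseteq\Phi$. We first check that the points just right of $h$ lie in $A$. Any two components of $\Phi\setminus K$ are separated by a cycle of $Y$ within $V_{i+1}$, or by a non-oriented path of $Y$ between two live ports that is closed up along the boundary of $\Phi$. Closing such a path through $T$ instead changes it by a circulation within $X$, whose potential is constant on $\Phi$. So different components cannot meet the same face of $Y$ in the embedding of $U_{i+1}$. This proves the assertion.

If $h\notin K$, then the backward path from $h$ to $p$ lies inside $A$. If $h\in K$, then $h$ lies on $\Pi$, and the backward path initially follows $\Pi$. If it never deviates, then $p$ is the port of $\Pi$. Otherwise it takes an edge outside $K$ into a face on the right of $\Pi$. It stays inside this face, as $u$ reaches none of its further vertices, while $\Pi$ follows the left side of the face down to its bottom.

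So unless $p$ lies on $\Pi$, it lies inside a face of $K$ whose left side $\Pi$ follows from a vertex of $V_{i+1}$ down to the bottom. This face meets both layers. Its two sides therefore contain the two live ports cyclically nearest to $p$. In every case the port of $\Pi$ is listed in~(d).
\end{proof}

\section{Proof of Theorem~\ref{t:scc}}\label{s:scc}

We may assume that $S$ has at least two vertices. Replace each vertex $x$ of $S$ by a counterclockwise directed cycle, its \emph{ring}, with one node for each edge of $G$ incident to $x$. Keep the edges of $S$, and call the nodes of all other edges \emph{sockets}. The resulting graph $S'$ is strongly connected. The failure of $x$ corresponds to deleting the edges of its ring. We let $y$ also denote any node on the ring of $y$.

Let $H^+$ be the dual of $S'$, with each dual edge directed from the left face to the right face. It is acyclic, since a directed cycle would give a directed cut of $S'$. Its faces are the nodes of $S'$. The inside of the ring of $x$ is a source of $H^+$. We call it a \emph{center}, denote it by $x$ too, and call its out-edges \emph{spokes}. Let $H$ be $H^+$ without the centers, and let $H^-$ be $H^+$ with all spokes reversed. We apply Theorem~\ref{t:dag} to $H^+$ and to $H^-$.

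A \emph{route} from a center $x$ to a center $x'$ is a nonempty directed path of $H^+$ from $x$, followed by a spoke of $x'$ traversed backwards. For a target node $t$, the \emph{weight} of a walk is its weight $w_{t,y}$ in $H^+$.

\begin{lemma}\label{l:cert}
A node $t$ is unreachable from $y$ after the failures iff some closed walk made of routes between failed centers has positive weight. This walk can be chosen to be a simple cycle.
\end{lemma}
\begin{proof}
The potential of such a walk does not decrease along any surviving edge of $S'$, and it is larger at $y$ than at $t$. So $t$ is unreachable. Conversely, the indicator of the set reachable from $y$ is the potential of a circulation of weight $1$. This circulation is negative only on spokes of failed centers. Decompose it into simple cycles and take one of positive weight. It visits a failed center, because $H^+$ is acyclic.
\end{proof}

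Theorem~\ref{t:dag} does not apply to routes directly, since a plane graph cannot give every center both its spokes and their reverses at two separate vertices. The next lemma gets around this.

\begin{lemma}\label{l:route}
After linear preprocessing, the following takes $O(1)$ time. Given centers $x,x'$ and nodes $y,t$ outside their rings, list $O(1)$ spokes of $x'$ such that:
\begin{enumerate}
\item if $x\neq x'$ and there is a route from $x$ to $x'$, then one of maximum weight ends with a listed spoke;
\item if $x=x'$ and there is a route of positive weight from $x$ to $x$, then one such route ends with a listed spoke.
\end{enumerate}
\end{lemma}

\subsection{The query algorithm}

We first test whether a given socket $t$ is reachable from $y$. If the ring of $t$ has failed, it is not. Otherwise, for each ordered pair of failed centers, we compute the largest weight of a route that ends with a listed spoke. This takes $O(1)$ queries in $H^+$. By Lemmas~\ref{l:cert} and~\ref{l:route}, $t$ is unreachable iff the resulting weighted digraph on $F$ has a positive cycle. The test takes $O(k^3)$ time.

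Let $f$ be the face of $S'$ containing $g$. It is a vertex of $H$. For each failed center $x$, use Theorem~\ref{t:dag} to list the last edge of $\Pb_y(x,f)$ in $H^+$ and the first edge of $\Pb_y(f,x)$ in $H^-$, if these paths exist. The listed edges at $f$ cut the boundary of the face $f$ into $O(k)$ arcs.

We claim that on each arc either all nodes are reachable or none is. Suppose a node $t$ on $f$ is unreachable, and take a simple cycle as in Lemma~\ref{l:cert}. If it passes through $f$, replace its segments from the previous center to $f$ and from $f$ to the next center by the extremal paths above. By Lemma~\ref{l:extremal} the weight stays positive. The new closed walk uses only listed edges at $f$, so its potential is constant on the arc of $t$. By Lemma~\ref{l:cert}, the whole arc is unreachable.

We test one socket on each arc that has one, in $O(k^4)$ total time. The sockets on $f$ have the same cyclic order as their edges around $S$ in $D$, up to direction. For each reachable arc we output the wedge between the edges of its first and last socket. It remains to prove Lemma~\ref{l:route}.

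\subsection{Routes between distinct centers}

Call a path \emph{optimal} if it has maximum weight among the paths with the same ends. This does not depend on the walks $\rho$.

\begin{lemma}\label{l:proxy}
In a plane DAG, suppose $u$ reaches $m\neq u$ and $m$ reaches $v$. Then either all $u\to m$ paths are optimal, or some optimal one begins with the first edge of $\Pi_t(u,v)$ or of $\Pb_y(u,v)$.
\end{lemma}
\begin{proof}
The case $m=v$ is Lemma~\ref{l:extremal}. Otherwise, each edge of $K(u,v)$ outside $K(u,m)$ leads to $v$ by a path avoiding $K(u,m)$. So every face of $K(u,m)$, except the one containing $v$, is a face of $K(u,v)$. If $t$ lies in such a face, then $\Pi_t(u,m)$ and $\Pi_t(u,v)$ coincide up to its top. The same holds for $y$ and $\Pb_y$. In the remaining case $t$ and $y$ lie in one face of $K(u,m)$, and all $u\to m$ paths have equal weight.
\end{proof}

We prove item 1 of Lemma~\ref{l:route}. It suffices to list the first or the last spoke of an optimal route. Indeed, if the first spoke has head $z$, we may continue with $\Pi_t(z,x')$ in $H^-$, whose last edge Theorem~\ref{t:dag} lists.

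Divide $H^+$ into layers as in Section~\ref{s:dag}. Centers are sources, so they lie in odd layers. If a route exists, then $x$ and $x'$ reach a common vertex, so their layers differ by $0$ or $2$.

Suppose they differ by $2$. We prepare two plane DAGs. In one we reverse the spokes of the centers whose layer is $1$ modulo $4$, and in the other those whose layer is $3$ modulo $4$. In one of them the routes are exactly the $x\to x'$ paths, and Theorem~\ref{t:dag} applies.

Now let $x,x'\in V_i$, and consider an optimal route. Its inner vertices lie in $V_{i-1}\cup V_i\cup V_{i+1}$. We take the union of the lists for the following three cases.

\textbf{1.} The route has an inner vertex in $V_i$ and none in $V_{i-1}$. Let $m$ be its last inner vertex in $V_i$. The rest of the route avoids the earlier layers and the graph $K(x)$ of $U_i$. So $m$ lies on the boundary of the face of $K(x)$ containing $x'$. Hence it lies on $\Pi_c(x,r)$ or on $\Pb_c(x,r)$, where $c$ is a corner at $x'$ and $r$ is the sink of $U_i$. We list the first edges of these two paths, of $\Pi_t(x,r)$, and of $\Pb_y(x,r)$, using Lemmas~\ref{l:locate} and~\ref{l:single}. By Lemma~\ref{l:proxy}, some optimal $x\to m$ path starts with one of them.

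\textbf{2.} The route has a vertex in $V_{i-1}$. Let $m$ be the first such vertex. Add to $U_{i-1}$ the centers of $V_i$ that have spokes into $V_{i-1}$, as sources with these spokes. The result is a plane single-sink DAG. Lemma~\ref{l:locate} locates faces in it if we lower the levels of all such centers by one and choose a suitable spanning tree. The part of the route after $m$, read backwards, is an $x'\to m$ path in this graph. The part before $m$ shows that $m$ lies on the face of $K(x')$ containing $x$. We proceed as in case 1, with $y$ and $t$ exchanged, and obtain a list of last spokes.

\textbf{3.} All inner vertices lie in $V_{i+1}$. Here we consider only spokes from $V_i$ into $V_{i+1}$. Take a spanning tree of $H^+$ in which each vertex of each layer $V_j$ is joined to its parent by an out-edge in $U_j$. The centers of $V_i$ are leaves of its restriction to $V_0\cup\dots\cup V_i$. Walking around this restriction orders the spokes linearly, and the spokes of each center are consecutive. Two paths through $V_{i+1}$ whose end spokes interleave in this order share a vertex of $V_{i+1}$. By symmetry assume that $x$ comes before $x'$.

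For a center $c$, let $o(c)$ be its first spoke whose head reaches the head of a spoke of a later center. Let $j(c)$ be its last spoke whose head is reachable from the head of a spoke of an earlier center. All these spokes are found in linear time by dynamic programming. Replace each center $c$ by a sink, which gets the reversed spokes up to $j(c)$, and a source, which gets the remaining ones. Together with $H$, and over all layers at once, this gives a plane DAG. We preprocess it with Theorem~\ref{t:dag}.

Let $e$ be the first spoke of our route. Its last spoke is at most $j(x')$. If $j(x)$ is undefined or $e>j(x)$, then the route is a path from the source of $x$ to the sink of $x'$ in the new DAG. Every such path is a route, so Theorem~\ref{t:dag} lists the last spoke of an optimal one.

Otherwise $o(x)\leq e\leq j(x)$. We list $o(x)$ and $j(x)$ as first spokes, and may now assume $o(x)<e<j(x)$. Let $v$ be the head of $j(x)$. The paths that define $o(x)$ and $j(x)$ have interleaving ends. So there is a directed path $M$ from the head of $o(x)$ to $v$. The ends of $M$ interleave with those of our route, so the two share a vertex $m$. Apply Lemma~\ref{l:proxy} to $x,m,v$ in $H^+$. Some optimal $x\to m$ path begins with $o(x)$, or with the first edge of $\Pi_t(x,v)$ or of $\Pb_y(x,v)$. We list these as well.

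\subsection{Routes from a center to itself}

We prove item 2 of Lemma~\ref{l:route}. Here we identify $y$ and $t$ with their vertices in $S$. If a positive route from $x$ to $x$ exists, then $y$ does not reach $t$ in $S-x$. It suffices to find one edge of the ring of $x$ whose deletion separates $y$ from $t$ in $S'$. The proof of Lemma~\ref{l:cert} then gives a positive route that ends with the dual spoke of this edge.

For two distinct roots of $S$ we precompute spanning trees to and from the root, and the dominator trees of $S$ and of its reverse. This takes linear time~\cite{BGKRTW08}. Use a root $s\neq x$. Then $x$ lies on all $s\to t$ paths or on all $y\to s$ paths. By symmetry assume the former. The tree walk $y\to s\to t$ passes through $x$. Let $e$ be the edge by which it first arrives there. It is found by a level ancestor query.

Let $B$ be the set of vertices that reach $t$ in $S-x$, and let $O$ be the set of edges from $x$ to $B$. These are the only edges of $S$ that enter $B$. Going around the ring from $e$, let $g_1,\dots,g_q$ be the edges of $O$. We claim that deleting the ring edge that enters the node of $g_1$ separates $y$ from $t$.

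Let $\Omega$ be the subgraph of $S'$ induced by the rings of $B$ and the ring segment from $g_1$ to $g_q$. After the deletion, a path can enter $\Omega$ only through an edge $e'$ of $S$ that ends on the segment, between some $g_j$ and $g_{j+1}$. The set $B$ is connected. So $g_j$, $g_{j+1}$, the segment between them, and a non-oriented path through $B$ form a cycle of $\Omega$ that separates $e'$ from $e$. The walk from $y$ to $e$ avoids $\Omega$. Hence no path from $y$ can get to $e'$ before meeting $\Omega$. This proves the claim.

To find $g_1$ we use the derived graphs of the dominator tree~\cite{GT16}. Let $S_x$ be obtained from the subgraph induced by the vertices dominated by $x$, as follows. For each child $c$ of $x$, contract the set of vertices dominated by $c$. Then delete loops and the edges into $x$. The set dominated by $c$ can be entered only at $c$, and $c$ reaches all of it without leaving it. So $O$ is the set of first edges of the paths of $S_x$ from $x$ to the child of $x$ that dominates $t$.

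Each edge of $S$ appears in at most one graph $S_x$, namely that of the immediate dominator of its head. So all these graphs are built in linear time. Each is a plane minor of $S$ in which the cyclic order at $x$ is unchanged. An embedding with this order is found in linear time by temporarily replacing $x$ with a wheel. We contract the strongly connected components of each $S_x$ and apply Theorem~\ref{t:dag}. As in the proof of Lemma~\ref{l:block}, this yields the edges of $O$ nearest to $e$ on either side, and hence $g_1$, in $O(1)$ time. This completes the proofs of Lemma~\ref{l:route} and Theorem~\ref{t:scc}.

\end{document}
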